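\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dih}{\mathbb{D}}
\newcommand{\drift}{\mathcal{L}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\sk}[1]{\langle #1\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Self-shrinkers for mean curvature flow\\
with arbitrary genus and one conical end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every genus is attained by a complete, embedded self-shrinker in $\R^3$ with exactly one end, this end being asymptotically conical. Such surfaces were predicted by Ilmanen and, apart from the plane, were known to exist only for sufficiently large genus. The same proof gives self-shrinkers of every positive genus with exactly two asymptotically conical ends. The surfaces are obtained by a degree argument which starts from a triply periodic minimal surface and preserves the signs of two components of the unit normal.
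\end{abstract}

\section{Introduction}

Tangent flows at singularities of mean curvature flow move by homotheties. Which changes of topology can take place at a single point of the flow is therefore governed by the following class of surfaces.

\begin{definition}
A surface $\Sigma\subset\R^3$ with unit normal $\nu=(\nu_1,\nu_2,\nu_3)$ and mean curvature $H=\Div_\Sigma\nu$ is a \emph{self-shrinker} if $H=\frac12\sk{x,\nu}$. Equivalently, it is critical for the \emph{Gaussian area} $F(\Sigma)=\frac1{4\pi}\int_\Sigma e^{-\abs{x}^2/4}$. An end $E$ of $\Sigma$ is \emph{asymptotically conical} if, as $\tau\to\infty$, the surfaces $\tau^{-1}E$ converge in $C^\infty_{\mathrm{loc}}(\R^3\setminus\{0\})$ with multiplicity one to the cone over a smooth, embedded, closed curve in the unit sphere.
\end{definition}

By a theorem of Brendle \cite{Brendle}, planes, cylinders and the sphere exhaust the properly embedded self-shrinkers of genus zero. Following numerical experiments, Ilmanen \cite{Ilmanen} conjectured that there are embedded self-shrinkers with one end and any given genus. For sufficiently large genus, they were constructed by Kapouleas, Kleene and M{\o}ller \cite{KKM} and by X.~Nguyen \cite{Nguyen}, who desingularised the union of a sphere and a plane. Buzano, H.~Nguyen and Schulz \cite{BNS} used min-max theory to obtain, for every $g$, a noncompact self-shrinker $\Theta_g$ of genus $g$ with dihedral symmetry $\dih_{g+1}$. They determined the number and the type of its ends only for large $g$. Hoffman, Mart\'in and White \cite{HMW} produced examples of the same kind as tangent flows, and point out that for low genus it is in general not known whether cylindrical ends are absent. Our main result controls the ends for every genus.

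\begin{theorem}\label{thm:main}
For every integer $g\geq1$ and $b\in\{1,2\}$ there is a complete, connected, properly embedded self-shrinker $\Xi_{g,b}\subset\R^3$ with genus $g$ and exactly $b$ ends, all of which are asymptotically conical. It has the following additional properties.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item It is invariant under the group of order $8$ generated by the reflections across $\{x_1=0\}$ and $\{x_2=0\}$ and by
\begin{equation}\label{eq:iota}
\iota(x)=\begin{cases}(x_2,x_1,-x_3)&\text{if }b=1,\\ (x_1,x_2,-x_3)&\text{if }b=2.\end{cases}
\end{equation}
\item It meets the vertical axis $\xi_0=\{x_1=x_2=0\}$ in exactly $2g+b$ points. Its normal satisfies $x_1\nu_1>0$ where $x_1\neq0$, and $x_2\nu_2<0$ where $x_2\neq0$.
\item Its Gaussian area is bounded independently of $g$.
\end{enumerate}
\end{theorem}

Together with the plane and the cylinder, this realises every orientable surface of finite genus with one or two ends as an embedded self-shrinker. Lee and Zhao \cite{LZ} proved that every asymptotically conical self-shrinker models a singularity of the flow of some closed, embedded surface. Hence we also obtain the following.

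\begin{corollary}
For every $g\geq1$ there is a closed, embedded surface in $\R^3$ whose mean curvature flow develops a singularity modelled on a self-shrinker of genus $g$ with a single, asymptotically conical end.
\end{corollary}

The group in (i) contains a copy of $\dih_2$, so $\Xi_{1,1}$ has the symmetry, the genus and the end expected of $\Theta_1$ in \cite{BNS}. For $g\geq2$ the handles of $\Xi_{g,1}$ are arranged along a line rather than a circle, and we do not obtain $\dih_{g+1}$-symmetry. In particular, we do not decide whether the min-max surface $\Theta_g$ itself has one end for small $g$. Saddle-shaped self-shrinkers with holes along a line were already suggested by the numerical work of Chopp and Ilmanen (see \cite{Chopp,Ilmanen}).

Self-shrinkers with two ends and any genus $g\geq2$, with other symmetries, were found by Ilmanen and White \cite{IW}; see also Ketover \cite{Ketover}. Thus for $b=2$ only the topological type $g=1$ is new. Examples of large genus with more ends are due to Shao and Zou \cite{SZ}.

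The article is organised in two steps. In Section~\ref{sec:periodic} we construct closed weighted minimal surfaces in a three-torus which cross the vertical axis $2g+b$ times and satisfy a periodic version of the inequalities in (ii). In Section~\ref{sec:limit} we let the periods tend to infinity and the weight tend to the Gaussian. A flux estimate shows that no crossing escapes to infinity, and the inequalities in (ii) then determine the ends.

The degree theory for minimal surfaces which underlies Section~\ref{subsec:degree} is that of White \cite{White91}. The scheme of first constructing periodic surfaces by a parity argument and then preventing the loss of handles in a limit was used by Hoffman, Traizet and White \cite{HTW} for helicoids with genus. Our starting surface is Schwarz's CLP surface. Its uniqueness in our class is akin to a theorem of Meeks and Wolf \cite{MW} on Scherk's surfaces, and we prove its nondegeneracy by the method of Montiel and Ros \cite{MR}. The use of instability to exclude multiplicity is due to Colding and Minicozzi \cite{CM}. Like \cite{BNS}, we rely on L.~Wang's description \cite{Wang} of the possible ends (Theorem~\ref{thm:wang} below).

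\section{Existence of periodic surfaces with given topology}\label{sec:periodic}

Fix $g\geq1$ and $b\in\{1,2\}$ and set $k=2g+b$. Given $R,T>0$, let
\[
P=[0,2R]^2\times[-T,T],\qquad \Lambda=\{x_1=x_2=R\},\qquad M=\R^3/(4R\Z\times4R\Z\times4T\Z).
\]
Let $G$ be the finite group of isometries of $M$ generated by the reflections across the faces of $P$, the rotation $\vartheta$ of angle $\pi$ around $\Lambda$, and the map $\iota$ from \eqref{eq:iota}. We identify subsets of $M$ with their lifts to $\R^3$. Throughout,
\begin{equation}\label{eq:f}
f(x)=\phi(x_1)+\phi(x_2)+\psi(x_3),
\end{equation}
where $\phi$ and $\psi$ are smooth and even with periods $2R$ and $2T$ respectively. Then $f$ is $G$-invariant. A surface is minimal for the metric $e^{-f}g_{\R^3}$ if and only if
\begin{equation}\label{eq:H}
H=\sk{Df,\nu}.
\end{equation}
All geometric quantities refer to the Euclidean metric, and $A$ is the second fundamental form. Since $\Delta\nu=\nabla H-\abs{A}^2\nu$ and $D^2f$ is diagonal, each component of the normal of a solution satisfies the linear equation
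\begin{equation}\label{eq:nu}
\Delta\nu_i-\sk{Df,\nabla\nu_i}+\bigl(\abs{A}^2+D^2f(\nu,\nu)-\partial_i^2f\bigr)\nu_i=0.
\end{equation}
We will use the following compactness theorem twice.

\begin{theorem}[{White \cite[Theorem 1.1]{White18}}]\label{thm:white}
Let $\Sigma_j$ be properly embedded surfaces in a three-manifold, minimal with respect to a smoothly convergent sequence of metrics, with locally uniformly bounded area and genus. Then a subsequence converges, smoothly away from a discrete set, to a smooth, properly embedded minimal surface. On a component of multiplicity one the convergence is smooth everywhere. A two-sided component of higher multiplicity is stable.
\end{theorem}

\subsection{Admissible surfaces}

\begin{definition}\label{def:adm}
A smooth, closed, connected, embedded surface $\Sigma\subset M$, bounding an open set $K$ with outer normal $\nu$, is \emph{admissible} if the following holds.
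\begin{enumerate}[label={\normalfont(\alph*)},nosep]
\item The reflections across the faces of $P$ preserve $K$, and $\vartheta$ interchanges $K$ and $M\setminus\overline K$. The map $\iota$ interchanges these two sets if $k$ is odd and preserves them if $k$ is even.
\item The functions $\nu_1/\sin(\frac{\pi x_1}{2R})$ and $-\nu_2/\sin(\frac{\pi x_2}{2R})$ are positive on all of $\Sigma$.
\item $\Sigma$ meets $\xi_0\cap P$ in exactly $k$ points, and $(0,0,T)\in K$.
\end{enumerate}
\end{definition}

Condition (a) implies that $\Sigma$ contains $\Lambda$, meets the faces and edges of $P$ orthogonally and avoids the vertices of $P$. In particular, the quotients in (b) extend smoothly across the zeros of their denominators. Among surfaces satisfying (a), conditions (b) and (c) are open in the $C^2$-topology. We denote the heights of the points in (c) by $z_1<\dots<z_k$, call the planes $\{x_1=0\}$ and $\{x_2=0\}$ the \emph{walls}, and set
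\[
Q=\Sigma\cap\bigl([0,R]^2\times[-T,T]\bigr),\qquad Q^c=Q\cap\{x_3=c\}.
\]

\begin{lemma}\label{lem:structure}
Let $\Sigma$ be admissible. Then every segment in $P$ parallel to $e_1$ or $e_2$ meets $\Sigma$ at most once, and $\Sigma\cap P=Q\cup\vartheta(Q)$. Each slice $Q^c$ is a single arc from a point $p(c)$ on a wall to $\Lambda$, along which $x_1$ and $x_2$ strictly increase. The curve $p$ is continuous and changes wall exactly at $z_1,\dots,z_k$. The points $p(z_j)$ are nondegenerate saddles of $x_3$, which has no other critical points in $Q$. Finally, $Q$ is a disc, and the genus of $\Sigma$ is bounded in terms of $k$.
\end{lemma}

\begin{proof}
Consider a segment in $P$ with direction $e_1$. By (b), at an intersection with $\Sigma$ in $\{0<x_1<2R\}$ it passes transversally from $K$ to $M\setminus\overline K$. At an intersection in $\{x_1=0\}$ we have $\nabla_{e_1}\nu_1>0$, so it continues in $M\setminus\overline K$. Similarly, at an intersection in $\{x_1=2R\}$ it arrives from $K$. Hence there is at most one intersection, preceded by $K$ and followed by $M\setminus\overline K$. The same holds for the direction $-e_2$. Consequently, distinct points $x,y\in\Sigma\cap P$ of equal height satisfy
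\begin{equation}\label{eq:order}
(x_1-y_1)(x_2-y_2)>0.
\end{equation}
Taking $y\in\Lambda$ gives $\Sigma\cap P=Q\cup\vartheta(Q)$.

By (b), the normal of $Q$ is vertical only on $\xi_0$. Near such a point, $\Sigma$ is the graph of a function which is even in $x_1$ and $x_2$ and whose two pure second derivatives have strictly opposite signs. Thus from any point of $Q^c$ we can follow the slice with $x_1+x_2$ increasing until we reach $\Lambda$, and with $x_1+x_2$ decreasing until we reach a wall. By \eqref{eq:order} this arc is all of $Q^c$, and only its initial point $p(c)$ lies on a wall. The graph of $p$ is compact, so $p$ is continuous, and $p$ changes wall at each saddle. The map $(x_1+x_2,x_3)$ is a homeomorphism from $Q$ onto the disc $\{(s,c)\mid p_1(c)+p_2(c)\leq s\leq2R,\ \abs{c}\leq T\}$. So $\Sigma$ consists of $16$ copies of a polygon with $k+4$ sides.
\end{proof}

\begin{lemma}\label{lem:strict}
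For solutions of \eqref{eq:H}, condition {\normalfont(b)} in Definition~\ref{def:adm} may be replaced by the condition $\nu_1\geq0\geq\nu_2$ on $\Sigma\cap P$.
\end{lemma}

\begin{proof}
By symmetry, $\nu_1\geq0$ on $\Sigma\cap\{0\leq x_1\leq2R\}$. If $\nu_1$ vanished at an interior point of this set, then \eqref{eq:nu}, the strong maximum principle and unique continuation would give $\nu_1\equiv0$. The connected surface $\Sigma\supset\Lambda$ would then be the torus $\{x_2=R\}$, contrary to (c). Thus $\nu_1>0$ in the interior, and Hopf's lemma gives $\nabla\nu_1\neq0$ on the boundary. The same applies to $-\nu_2$.
\end{proof}

\begin{lemma}\label{lem:compact}
The set $\mathcal Z$ of pairs $(t,\Sigma)$, where $t\in[0,1]$ and $\Sigma$ is an admissible surface with $H=t\sk{Df,\nu}$, is compact in the smooth topology.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:structure} and the area formula, $\int_Q(\abs{\nu_1}+\abs{\nu_2})\leq4RT$. The vector field $Y=(x_1,x_2,0)$ has $\Div_\Sigma Y=1+\nu_3^2$ and is orthogonal to the conormal along $\partial Q\setminus\Lambda$. Hence
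\[
\operatorname{area}(Q)\leq\int_Q H\,(x_1\nu_1+x_2\nu_2)+2\sqrt2\,RT
\]
is bounded on $\mathcal Z$. Theorem~\ref{thm:white} therefore applies to any sequence $(t_j,\Sigma_j)$ in $\mathcal Z$ with $t_j\to t$. The limit $\Sigma$ contains $\Lambda$. It is connected, since by the monotonicity formula the convergence also holds in the Hausdorff sense.

Choose a point of $\Lambda$ near which the convergence is smooth. The tangent plane of $\Sigma$ there is vertical, so it is transverse to $e_1$ or to $e_2$. By the first statement of Lemma~\ref{lem:structure}, the multiplicity is one. Thus the convergence is smooth everywhere. Conditions (a) and (c) pass to the limit, and (b) follows from Lemma~\ref{lem:strict} applied to $tf$.
\end{proof}

\subsection{The unweighted problem}

A function $w$ on an admissible surface is called \emph{equivariant} if the vector field $w\nu$ is $G$-equivariant. Such a function vanishes on $\Lambda$ and has zero conormal derivative on the rest of $\partial Q$.

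\begin{lemma}\label{lem:flat}
There is $\lambda_k\geq1$ such that for $T\geq\lambda_kR$ there is exactly one admissible surface with $H=0$. It has no nonzero equivariant Jacobi field.
\end{lemma}

\begin{proof}
Let $\Sigma$ be admissible with $H=0$. The function $v=x_3$ is harmonic on the disc $Q$, with zero conormal derivative along $p$ and along $\Lambda$. Its conjugate $u$ is therefore constant on these two curves, and it is strictly monotone on each slice. Hence we may parametrise $Q$ conformally by $\zeta=u+iv\in[0,U]\times[-T,T]$, with $u=0$ along $p$. Here
\[
U=\int_{Q^c}\abs{\nabla x_3}\leq2R.
\]
Repeated reflection extends the parametrisation to the strip $S=[0,U]\times\R$, and the heights $z_j$ to an increasing sequence $(z_j)_{j\in\Z}$ with $z_{j+2k}=z_j+4T$. Let $I_j=(z_j,z_{j+1})$ and $\ell_j=z_{j+1}-z_j$.

By conformality, $X=x_1+ix_2$ satisfies
\begin{equation}\label{eq:W}
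X_u=e^{i\alpha}\cosh\beta,\qquad X_v=ie^{i\alpha}\sinh\beta
\end{equation}
away from the points $iz_j$, for some real functions $\beta$ and $\alpha\in[0,\frac\pi2]$. The equations $X_{uv}=X_{vu}$ and $X_{uu}+X_{vv}=0$ say that $\Omega=\beta+i\alpha$ is holomorphic. On $\{u=U\}$ we have $\beta=0$ and hence $\alpha_u=0$. On $\{0\}\times I_j$ we have alternately $\alpha=0$ (where $x_1=0$) and $\alpha=\frac\pi2$ (where $x_2=0$). These conditions determine the bounded harmonic function $\alpha$, and thus $\beta$. Summing the functions $\frac12\log\cot\frac{\pi(\zeta-iz_j)}{4U}$ with alternating signs, we find
\begin{equation}\label{eq:beta}
\beta=\pm\frac12\sum_{j\in\Z}(-1)^j\artanh\frac{\cos(\pi u/2U)}{\cosh(\pi(v-z_j)/2U)}.
\end{equation}
Moreover, $X(0,z_j)=0$ for all $j$, so
\begin{equation}\label{eq:period}
\int_{I_j}\sinh\beta(0,v)\,dv=0.
\end{equation}
In Claims 1 and 2 we rescale so that $U=\frac\pi2$.

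\medskip\noindent\emph{Claim 1.} If $T/R$ is sufficiently large, then $\ell_j\geq\log10$ for all $j$.

\smallskip\noindent\emph{Proof of Claim 1.}
Consider a sequence of counterexamples with $T/R\to\infty$. Then $T\to\infty$ because $2R\geq U$. Along a subsequence there are adjacent intervals $I,I'$ among the $I_j$ such that the length of $I$ tends to infinity and that of $I'$ stays bounded. Say $\alpha=0$ on $\{0\}\times I$; in the other case exchange the roles of $x_1$ and $x_2$.

Let $v\in I$ have distance $d\geq1$ from $\partial I$. Then $\beta(\cdot,v)=O(e^{-d})$ because the series \eqref{eq:beta} alternates, and $\alpha(\cdot,v)=O(e^{-d})$ by the decay of harmonic measure in the doubled strip. So $X_u(\cdot,v)=1+O(e^{-d})$, while $x_1(0,v)=0$ and $X(U,v)=R+iR$. Choosing the midpoint of $I$ shows that $R\to U$.

The bounded harmonic function $h=x_2-\frac RUu$ is nonnegative on $\partial S$, hence on $S$. If $v\in I$ has a fixed, large distance $d$ from $I'$, then eventually $h(\frac U2,v)=\frac R2+O(e^{-d})\geq\frac U4$. By \eqref{eq:period} there is $v^*\in I'$ with $\beta(0,v^*)=0$. Since $h(0,v^*)=0$ and $\abs{v-v^*}$ is bounded, Harnack's inequality and Hopf's barrier in the disc of radius $\frac U2$ around $(\frac U2,v^*)$ bound $h_u(0,v^*)$ from below by a positive constant. However, $h_u(0,v^*)=1-\frac RU\to0$ by \eqref{eq:W}, a contradiction.

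\medskip\noindent\emph{Claim 2.} If $\ell_j\geq\log10$ for all $j$, then all $\ell_j$ are equal.

\smallskip\noindent\emph{Proof of Claim 2.}
Let $\tau_j=e^{-\ell_j}\leq\frac1{10}$ and suppose that $\mu=\max_j\abs{\tau_{j+1}-\tau_{j-1}}$ is positive. Shifting the index and reversing $v$ if necessary, we may assume $\tau_1-\tau_{-1}=\mu$. For $v\in I_0$ set $a=e^{z_0-v}$ and $a'=e^{v-z_1}$. Then \eqref{eq:beta} reads
\begin{gather*}
\pm\beta(0,v)=\artanh a-\artanh a'+\omega_+(a')-\omega_-(a),\\
\omega_\pm(a)=\sum_{n\geq1}(-1)^{n-1}\artanh(a\tau_{\pm1}\cdots\tau_{\pm n}).
\end{gather*}
Since $\abs{\tau_n-\tau_{-n}}\leq n\mu$, the products $\tau_1\cdots\tau_n$ and $\tau_{-1}\cdots\tau_{-n}$ differ by at most $\frac12n(n+1)10^{1-n}\mu$. As $1\leq\artanh'\leq2$ on $[0,\frac1{10}]$, we obtain for $0<a<1$
\[
\omega_+(a)-\omega_-(a)\geq a\mu\Bigl(1-\sum_{n\geq2}n(n+1)10^{1-n}\Bigr)\geq\frac{a\mu}4 .
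\]
The reflection $v\mapsto v'=z_0+z_1-v$ exchanges $a$ and $a'$. Therefore $\beta(0,v)+\beta(0,v')$ has a strict, constant sign on $I_0$, and so has $\sinh\beta(0,v)+\sinh\beta(0,v')$. This contradicts \eqref{eq:period}. Hence $\ell_{j+2}=\ell_j$ for all $j$.

Suppose that the intervals with $\alpha=\frac\pi2$ are longer than the others. Then the harmonic function $\alpha(u,z_0+v)+\alpha(u,z_0-v)-\frac\pi2$ has nonnegative, nontrivial values on $\{u=0\}$ and zero normal derivative on $\{u=U\}$. Thus $\alpha(u,z_0)>\frac\pi4$ for $u>0$. This is impossible, since $X(\cdot,z_0)$ joins $0$ to $R+iR$. The opposite case is excluded in the same way.

\medskip\noindent\emph{Claim 3.} There is exactly one admissible surface with $H=0$ for which all $\ell_j$ are equal.

\smallskip\noindent\emph{Proof of Claim 3.}
For such a surface $z_j=-T+(2j-1)T/k$, and $\alpha(0,T)=\frac\pi2$ because $(0,0,T)\in K$. So only $U$ is undetermined. For any $U>0$ let $\Omega$ be the function with these data. By symmetry, $\alpha=\frac\pi4$ on $\{v=z_j\}$, and $\beta$ is odd in $v$ about the midpoint of each $I_j$. On the cell
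\[
S_j=[0,U]\times[z_j-T/k,\,z_j+T/k],
\]
$\abs{\beta}$ is therefore the Dirichlet Green's function of the rectangle obtained by doubling $S_j$ across $\{u=0\}$, with singularity $-\frac12\log\abs{\zeta-iz_j}$. It increases with $U$ and is bounded by the corresponding function for the strip, that is, by the $j$th term of \eqref{eq:beta}. Hence $\sigma(U)=\int_0^U\cosh\beta(u,z_j)\,du$ is continuous and strictly increasing, with $U\leq\sigma(U)\leq CU$. The necessary condition $\sigma(U)=\sqrt2R$ has exactly one solution. This proves uniqueness.

Conversely, take this $U$ and define $X$ by \eqref{eq:W} and $X(0,z_1)=0$. The symmetries just noted give $X(0,z_j)=0$ for all $j$ and $X(U,\cdot)=R+iR$. On an interval where $\alpha=0$ we have $x_1=0$ and, by Hopf's lemma, $\partial_v^2x_2=-\alpha_u\cosh\beta<0$, so that $x_2>0$. Likewise $x_2=0<x_1$ on the other intervals. Since $0<\alpha<\frac\pi2$ for $u>0$, the map $(X,v)$ embeds $[0,U]\times[-T,T]$ as a minimal disc $Q\subset[0,R]^2\times[-T,T]$ with increasing slices and normal
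\begin{equation}\label{eq:gauss}
\nu=(\sin\alpha,-\cos\alpha,\sinh\beta)/\cosh\beta .
\end{equation}
It meets the walls and $\{x_3=\pm T\}$ orthogonally. At $iz_j$ it is regular in the coordinate $(\zeta-iz_j)^{1/2}$, because $2\,dX=e^{\Omega}d\zeta+\overline{e^{-\Omega}d\zeta}$ and $e^{\Omega}$ has order $\pm\frac12$ there. By Schwarz reflection, $Q\cup\vartheta(Q)$ and its mirror images form a closed, connected, embedded minimal surface in $M$. Let $K$ be the side containing the edge $\{x_1=0,\,x_2=2R\}$. The data are symmetric under $\iota$, so (a) and (c) hold, and (b) follows from \eqref{eq:gauss} and Lemma~\ref{lem:strict}.

\medskip\noindent\emph{Claim 4.} This surface has no nonzero equivariant Jacobi field.

\smallskip\noindent\emph{Proof of Claim 4.}
The function $\Omega$ maps the interior of $S_j$ properly to a half-strip $\{0<\alpha<\frac\pi2,\ \pm\beta>0\}$. Its behaviour at $iz_j$ shows that the degree is one. By \eqref{eq:gauss}, the Gauss map takes the corresponding piece $Q_j\subset Q$ conformally onto an octant $O_j$ of the unit sphere. So for $w\in H^1(Q)$,
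\[
q(w):=\int_Q\bigl(\abs{\nabla w}^2-\abs{A}^2w^2\bigr)=\sum_{j=1}^k\int_{O_j}\bigl(\abs{\nabla w}^2-2w^2\bigr).
\]
The first two Neumann eigenvalues of an octant are $0$ and $6$. Thus $q(w)>0$ if $w\neq0$ has mean zero on each $O_j$, and any subspace on which $q$ vanishes has dimension at most $k$.

The functions $\nu_3\mathbf 1_{Q_j}$ belong to $H^1(Q)$, vanish on $\Lambda$ and span a $k$-dimensional space $V$ on which $q$ vanishes. If $w$ is an equivariant Jacobi field, integration by parts shows that $q$ vanishes on $V+\R w$. Hence $w\in V$. Then both $w$ and its conormal derivative vanish along $Q^T$, and $w=0$ by unique continuation.
\end{proof}

\subsection{Degree argument}\label{subsec:degree}

\begin{lemma}\label{lem:existence}
If $T\geq\lambda_kR$, then \eqref{eq:H} has an admissible solution for every $f$ as in \eqref{eq:f}.
\end{lemma}

\begin{proof}
Suppose that $\mathcal Z$ contains no pair with $t=1$. Near $(t,\Sigma)\in\mathcal Z$, write surfaces as normal graphs of equivariant $C^{2,1/2}$-functions. Then $H-t\sk{Df,\nu}$ defines a smooth map into the equivariant $C^{0,1/2}$-functions. Its linearisation in the surface variable is elliptic and self-adjoint for the weight $e^{-tf}$, so its range is complemented by its finite-dimensional kernel. For $w$ in this kernel, $w\nu$ extends to a smooth $G$-equivariant vector field on $M$. Surjectivity is an open condition and $\mathcal Z$ is compact by Lemma~\ref{lem:compact}. So there are finitely many such fields $Y_1,\dots,Y_N$ for which the equation
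\begin{equation}\label{eq:pert}
H-t\sk{Df,\nu}=\sum_{i=1}^Na_i\sk{Y_i,\nu}
\end{equation}
has surjective linearisation in $(\Sigma,a)$ at each point of $\mathcal Z\times\{0\}$.

Solutions of \eqref{eq:pert} are smooth, and those close to $\mathcal Z\times\{0\}$ are admissible. By the implicit function theorem, these solutions $(t,\Sigma,a)$ form a smooth manifold of dimension $N+1$ whose boundary is the part where $t=0$. By Lemma~\ref{lem:flat}, $\mathcal Z$ has exactly one point with $t=0$, and near it the manifold is a graph over $(t,a)$. Fix a small compact neighbourhood $\mathcal N$ of $\mathcal Z\times\{0\}$ in this manifold. The map $a\colon\mathcal N\to\R^N$ does not vanish on the frontier of $\mathcal N$. By Sard's theorem it has arbitrarily small regular values. The preimage of such a value is a compact one-manifold with exactly one boundary point, which is absurd.
\end{proof}

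\section{Behaviour for large periods}\label{sec:limit}

Let $R\geq4$ and $T=\lambda_kR$. Fix a smooth, even, $2$-periodic function $\phi_1$ which is nondecreasing on $[0,1]$ and equal to $s^2/4$ on $[0,\frac12]$, and set $\phi(s)=R^2\phi_1(s/R)$. Choose a smooth, even, $2T$-periodic function $\psi$ with
\begin{equation}\label{eq:psi}
\min\Bigl\{\frac z2,\frac{T^2(T-z)}4\Bigr\}\leq\psi'(z)\leq\frac z2,\qquad\abs{\psi''(z)}\leq T^2\qquad\text{for }0\leq z\leq T.
\end{equation}
For instance, let $\psi'$ be $\frac12\min\{z,T^2(T-z)\}$ with the corner rounded off. Let $\Sigma_R\subset\R^3$ be the lift of a solution given by Lemma~\ref{lem:existence}. In the ball $B_{R/2}$ it is a self-shrinker and satisfies
\begin{equation}\label{eq:mono}
x_1\nu_1\geq0\geq x_2\nu_2 .
\end{equation}
We write $r=(x_1^2+x_2^2)^{1/2}$ and $\drift=\Delta-\frac12\sk{x,\nabla\,\cdot\,}$. The following curvature estimate is standard.

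\begin{lemma}\label{lem:curv}
For every $C_0$ there is $C$ with the following property. Let $\Sigma\ni y$ be a properly embedded solution of \eqref{eq:H} in $B_\rho(y)$, where $\rho\abs{Df}+\rho^2\abs{D^2f}\leq C_0$. If $\nu_1$ or $\nu_2$ does not change sign, then $\abs{A}(y)\leq C/\rho$.
\end{lemma}

\begin{proof}
Otherwise, point selection and rescaling give surfaces with $\abs{A}(0)=1$ and $\abs{A}\leq2$ on larger and larger balls, and with $H\to0$ in $C^1$. By Schauder estimates, a subsequence converges locally in $C^2$ to a complete, nonflat minimal immersion whose Gauss image lies in a closed hemisphere. But the Gauss image of a complete, nonflat minimal surface is dense \cite{Osserman}.
\end{proof}

\subsection{Confinement of the saddles}

The next lemma shows that above a slice which is far from the axis, the surface cannot return to the axis.

\begin{lemma}\label{lem:flux}
There is $\rho_0$, independent of $R$, with the following property. If $1\leq Z\leq T$ and the slice $Q^Z$ of $\Sigma_R$ is disjoint from $\{r\leq\rho_0\}$, then $\abs{z_j}\leq Z+1$ for $j=1,\dots,k$.
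\end{lemma}

\begin{proof}
Let $\Phi=\phi(x_1)+\phi(x_2)$ and consider the flux $m(c)=\int_{Q^c}e^{-\Phi}\abs{\nabla x_3}$. Equation \eqref{eq:H} gives
\[
\Div_\Sigma\bigl(e^{-\Phi}\nabla x_3\bigr)=e^{-\Phi}\bigl(\sk{D\Phi,\nu}-H\bigr)\nu_3=-e^{-\Phi}\psi'(x_3)\nu_3^2 .
\]
The conormal of $Q$ is horizontal along the walls and along $\Lambda$. Hence for $Z\leq c\leq T$,
\begin{equation}\label{eq:flux}
m(c)+\int_{Q\cap\{Z<x_3<c\}}e^{-\Phi}\psi'(x_3)\nu_3^2=m(Z)\leq\delta:=\int_{\rho_0}^\infty e^{-s^2/32}\,ds .
\end{equation}
For the inequality, parametrise $Q^Z$ by $s=x_1+x_2>\rho_0$. The length element is at most $ds$ by Lemma~\ref{lem:structure}, and $\Phi\geq r^2/16\geq s^2/32$ on $Q$. Both terms on the left of \eqref{eq:flux} are nonnegative. Since $z_1=-z_k$, it suffices to show that $z_k>Z+1$ is impossible for small $\delta$. All constants below are independent of $R$, $Z$ and $\delta$.

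We first bound $T-z_k$ from below. On $Q^T$ we have $\abs{\nabla x_3}=1$. If $\delta<1/e$, then $Q^T$ cannot cross $\{1\leq r\leq2\}$, so $r\geq1$ at $p(T)$. Thus $\nu_1$ or $\nu_2$ does not change sign in $B_1(p(T))$. Lemma~\ref{lem:curv} with $\rho=1/T$ gives $\abs{A}\leq CT$ in $B_{1/2}(p(T))$. The curve $p([z_k,T])$ lies in a plane of symmetry, so its curvature is at most $\abs{A}$. It is vertical at $p(T)$, and it leaves $B_{1/2}(p(T))$ before reaching $\xi_0$. Therefore
\[
T-z_k\geq\eta/T
\]
for some constant $0<\eta<1$.

Now assume $z_k>Z+1$ and let $\rho=\eta/(4z_k)$. If $\abs{z-z_k}\leq\rho$, then $z>Z$ and $T-z\geq\eta/(2T)$, as one sees by distinguishing the cases $z_k\leq T/2$ and $z_k\geq T/2$. So \eqref{eq:psi} yields $\psi'(z)\geq\eta z_k/8=\eta^2/(32\rho)$. Using $1=\abs{\nabla x_3}^2+\nu_3^2$, the coarea formula and \eqref{eq:flux}, we get
\begin{equation}\label{eq:slab}
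\operatorname{area}\bigl(\Sigma_R\cap\{r\leq2,\ \abs{x_3-z_k}\leq\rho\}\bigr)\leq4e\,(2+32\eta^{-2})\,\delta\rho .
\end{equation}
On the other hand, $Q^{z_k}$ joins $\xi_0$ to $\Lambda$. It therefore contains the centres of at least $1/(2\rho)$ disjoint balls of radius $\rho$, with $r\leq1$ at each centre. In these balls $\abs{H}\leq2z_k\leq1/\rho$. By the monotonicity formula each of them contains area at least $\rho^2/C$. So the left side of \eqref{eq:slab} is at least $\rho/(2C)$, a contradiction if $\rho_0$ is large.
\end{proof}

\subsection{Convergence to a self-shrinker}

\begin{lemma}\label{lem:area}
Let $R_j\to\infty$ and let $\Sigma_j$ be properly embedded self-shrinkers in $B_{R_j}$, each bounding an open set whose outer normal satisfies \eqref{eq:mono}. Then the areas of the $\Sigma_j$ are locally uniformly bounded.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, almost every line parallel to $e_1$ meets $\Sigma_j$ at most once on each side of $\{x_1=0\}$, and similarly for $e_2$. Hence
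\begin{equation}\label{eq:proj}
\int_{\Sigma_j\cap B_\rho}\bigl(\abs{\nu_1}+\abs{\nu_2}\bigr)\leq C\rho^2 .
\end{equation}
By Lemma~\ref{lem:curv}, the curvatures are locally uniformly bounded in $\R^3\setminus\xi_0$.

Suppose that the areas are unbounded in a compact set disjoint from $\xi_0$. Along a subsequence, $\Sigma_j$ then contains $N_j\to\infty$ disjoint geodesic discs of a fixed small radius centred in this set, each a graph with uniform estimates. On at least half of them the integral of $\abs{\nu_1}+\abs{\nu_2}$ is $O(1/N_j)$. Among these, choose two whose centres have distance $o(1)$. Along a further subsequence both converge to the same horizontal disc, which lies in $\{x_3=0\}$ by the self-shrinker equation.

Remove from this plane a closed ray from the origin which misses the disc. The resulting slit plane is simply connected and disjoint from $\xi_0$. By the curvature bound and unique continuation, the two discs continue to graphs of functions $w_j,w_j'\to0$ on domains exhausting it. Since $\Sigma_j$ is embedded, we may assume $w_j<w_j'$. By Harnack's inequality, the normalised differences subconverge to a positive solution of $\drift w+\frac12w=0$. Hence
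\[
\int\abs{\nabla\varphi}^2e^{-r^2/4}\geq\frac12\int\varphi^2e^{-r^2/4}
\]
for all $\varphi$ in the weighted space $H^1_0$ of the slit plane. This fails for $\varphi=r^{1/2}\sin(\theta/2)$, where $\theta$ is the angle measured from the slit, because $\drift\varphi=-\frac14\varphi$. So the areas are locally bounded away from $\xi_0$.

Near the axis, apply the first variation formula to $Y=\chi_1(r)\chi_2(x_3)(x_1,x_2,0)$, where $\chi_1,\chi_2\geq0$ are cutoff functions and $\chi_1=1$ near $0$. The terms containing $\chi_1'$ are supported away from $\xi_0$. Those containing $\chi_2'$ or $H$ have the factor $x_1\nu_1+x_2\nu_2$ and are bounded by \eqref{eq:proj}. Thus the remaining term $\int_{\Sigma_j}\chi_1\chi_2(1+\nu_3^2)$ is bounded.
\end{proof}

By Lemmas~\ref{lem:structure} and \ref{lem:area}, Theorem~\ref{thm:white} applies. Along some sequence $R\to\infty$, the surfaces $\Sigma_R$ converge to a properly embedded self-shrinker $\Xi\subset\R^3$, which at this stage might be empty. A complete, properly embedded self-shrinker has quadratic area growth \cite{DX} and is therefore unstable \cite[Theorem 0.5]{CM}. So the convergence is locally smooth with multiplicity one.

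Consequently $\Xi$ has finite genus, has the symmetries in Theorem~\ref{thm:main}\,(i), and bounds an open set whose outer normal satisfies \eqref{eq:mono} and is equivariant under the reflections across the walls. Moreover, $\Xi$ is connected, since any two complete, properly embedded self-shrinkers intersect \cite[Appendix C]{CCMS}.

\begin{theorem}[{L.~Wang \cite[Theorem 1.1]{Wang}; for finite genus see \cite[Appendix A]{SW}}]\label{thm:wang}
A complete, properly embedded self-shrinker of finite genus in $\R^3$ has finitely many ends. Each end $E$ is either asymptotically conical or \emph{cylindrical}. The latter means that for some unit vector $\mathbf v$ the surfaces $E-\tau\mathbf v$ converge locally smoothly, as $\tau\to\infty$, to the cylinder of radius $\sqrt2$ around $\R\mathbf v$.
\end{theorem}

We represent the ends by the components of $\Xi$ outside a large ball. A cylindrical end, being an annulus, stays within bounded distance of the ray in direction $\mathbf v$.

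\begin{lemma}\label{lem:axis}
The set $\Xi\cap\{r\leq\rho\}$ is compact for every $\rho>0$, and $\Xi$ meets $\xi_0$ in exactly $k$ points.
\end{lemma}

\begin{proof}
Suppose that an end $E$ contains a divergent sequence with $r$ bounded and, say, $x_3\to+\infty$. If $E$ is cylindrical, then $\mathbf v=e_3$. But neither normal of the vertical cylinder satisfies \eqref{eq:mono}. So $E$ is conical and its cone contains $e_3$. Near this point, the mean curvature flow $\sqrt{-t}\,E$ extends smoothly to $t=0$. The same is true for the mirror image of $E$ across either wall. By the strong maximum principle, two smooth flows which are disjoint for $t<0$ cannot meet at $t=0$. Hence $E$ is invariant under both reflections. The limit of the normals of $\tau^{-1}E$ at $e_3$ is then fixed by both reflections, so it is vertical. This is impossible for a cone containing $e_3$.

We can therefore choose $Z\geq1$ such that $\Xi$ misses the compact disc $\{r\leq\rho_0,\ x_3=Z\}$. So does $\Sigma_R$ for large $R$ in our sequence. By Lemma~\ref{lem:flux}, the heights $z_1,\dots,z_k$ stay bounded. The intersections with $\xi_0$ are orthogonal and the convergence is smooth with multiplicity one, so their number is preserved.
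\end{proof}

\subsection{Determining the ends and the genus}

On $\Xi$, equation \eqref{eq:nu} becomes
\begin{equation}\label{eq:nuXi}
\drift\nu_i=-\abs{A}^2\nu_i .
\end{equation}

\begin{lemma}\label{lem:strictXi}
On $\Xi$, the functions $\nu_1/x_1$ and $-\nu_2/x_2$ extend to positive smooth functions.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:strict}, it suffices to exclude $\nu_i\equiv0$ for $i\in\{1,2\}$. In that case $\Xi$ is the product of a line and a properly embedded self-shrinking curve, hence a plane or a round cylinder \cite{AL}. It then has at most two transverse intersections with $\xi_0$, whereas $k\geq3$.
\end{proof}

\begin{lemma}\label{lem:conical}
Every end of $\Xi$ is asymptotically conical.
\end{lemma}

\begin{proof}
Let $E$ be a cylindrical end with direction $\mathbf v$. By Lemma~\ref{lem:axis}, $\mathbf v$ is not vertical. Suppose that its first component is positive; the other cases are analogous. After removing a compact set, we have $\overline E\subset\{x_1>0,\ \abs{x}>2\}$. Since $\drift\abs{x}^2=4-\abs{x}^2$, equation \eqref{eq:nuXi} gives $\drift(\nu_1+\varepsilon\abs{x}^2)<0$ on $E$ for every $\varepsilon>0$. The proper function $\nu_1+\varepsilon\abs{x}^2$ therefore attains its minimum on $\partial E$. Letting $\varepsilon\to0$ and using Lemma~\ref{lem:strictXi}, we obtain $\inf_E\nu_1=\min_{\partial E}\nu_1>0$. But $\nu_1$ has a zero on every round cylinder.
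\end{proof}

\begin{lemma}\label{lem:topology}
The surface $\Xi$ has exactly $b$ ends and genus $g$.
\end{lemma}

\begin{proof}
Let $Q=\Xi\cap\{x_1\geq0,\ x_2\geq0\}$. By Lemma~\ref{lem:strictXi}, the proof of Lemma~\ref{lem:structure} applies. It shows that the only critical points of $x_3$ are the $k$ saddles on $\xi_0$, and that each nonempty slice $Q^c$ is a single unbounded arc, which starts at a point $p(c)$ on a wall and along which $x_1$ and $x_2$ increase.

The set $J=x_3(\Xi)$ is an open interval, because $\Xi$ is connected and $x_3$ has no local extremum. The curve $p\colon J\to Q$ is continuous, by the implicit function theorem away from $\xi_0$ and by the local form of a saddle on $\xi_0$. It changes wall exactly at the saddles. The proper map $(x_1+x_2,x_3)$ is a homeomorphism from $Q$ onto $\{(s,c)\mid c\in J,\ s\geq p_1(c)+p_2(c)\}$. So $Q$ is a closed half-plane whose boundary is divided by $k$ vertices into $k+1$ arcs, lying alternately on the two walls.

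The surface $\Xi$ consists of four mirror images of $Q$. If $k$ is odd, the two unbounded boundary arcs of $Q$ lie on different walls, and the ends of the four copies join to form a single end. If $k$ is even, these arcs lie on the same wall, and the four ends join in pairs. Thus $\Xi$ has $b$ ends. Adding a point at each end gives a closed orientable surface with $k+b$ vertices, $2(k+1)$ edges and $4$ faces. Its Euler characteristic is $2+b-k=2-2g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\Xi_{g,b}=\Xi$. In view of Lemmas~\ref{lem:axis}--\ref{lem:topology}, only (iii) remains to be shown. Lemma~\ref{lem:area} involves no assumption on the genus, so the areas of $\Xi_{g,b}\cap B_3$ are bounded independently of $g$. Integrating $\drift\abs{x}^2=4-\abs{x}^2$ against $e^{-\abs{x}^2/4}$, which the quadratic area growth permits, gives $5F(\Xi_{g,b}\setminus B_3)\leq4F(\Xi_{g,b}\cap B_3)$.
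\end{proof}

\end{document}
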